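\documentclass[12pt]{article}
\usepackage{geometry}
\usepackage{amsthm,amsmath,amssymb,mathrsfs,enumerate,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{crl}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cM}{\mathscr{M}}
\newcommand{\oM}{\overline{\cM}}
\newcommand{\cH}{\mathscr{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\bw}{{\boldsymbol{w}}}
\newcommand{\bt}{{\boldsymbol{t}}}
\newcommand{\one}{{\boldsymbol{1}}}
\newcommand{\Ga}{\Gamma}
\newcommand{\De}{\Delta}
\newcommand{\ot}{\otimes}

\begin{document}
\title{A stabilization criterion for tautological classes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

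\begin{abstract}
We prove that a cohomology class on the moduli space of stable curves is tautological if and only if, after marked points are added, it extends to higher genus along the map which attaches fixed elliptic curves at these points. More precisely, the tautological ring of $\oM_{g,n}$ is the image of the full cohomology of one larger moduli space under an explicit algebraic correspondence. Dually, all tautological numbers of a cycle vanish if and only if this correspondence makes the cycle homologous to zero.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

An all-genus mirror theorem compares two collections of cohomology classes on the moduli spaces $\oM_{g,n}$, or the integrals of these classes. He, Polishchuk, Shen and Vaintrob~\cite{HPSV} proved such a theorem for every invertible polynomial $\bw$ with its maximal diagonal symmetry group $G_\bw$. Their computations take place in genus zero. The passage to higher genus rests on Teleman's classification~\cite{Tel} of semisimple cohomological field theories (CohFTs), which expresses every class of such a theory through boundary strata, $\kappa$-classes and $\psi$-classes.

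Classes which can be expressed in this way are called \emph{tautological}. They form a subring
$$RH^*(\oM_{g,n})\subset H^*(\oM_{g,n}),$$
where cohomology is taken with rational coefficients. This is the part of the cohomology in which one can compute. In general it does not even contain all algebraic classes~\cite{GP}. Faber and Pandharipande~\cite{FP05} and Levine and Pandharipande~\cite{LP} proposed that Gromov-Witten classes always belong to it. This is known, for example, for curves~\cite{Jan}, for complete intersections in projective space~\cite{ABPZ} and for many toric complete intersections~\cite{MR}. The same question can be asked for every Landau-Ginzburg model. The answer does not follow from the CohFT axioms alone, by the examples of Pandharipande and Zvonkine~\cite{PZ}.

One difficulty with such questions is that the tautological ring is defined by a list of generators. Its elements are known to have several special properties. They are algebraic, their restrictions to the boundary have algebraic K\"unneth components~\cite{GP}, and they generate only certain representations of the symmetric group~\cite{FP13}. These are necessary conditions, and they have been used to show that particular classes are not tautological. In this paper we give a condition which is both necessary and sufficient and makes no reference to generators.

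Fix a smooth curve $E$ of genus one with two distinct marked points $e$ and $e'$. For $k\ge 0$ consider the maps
\begin{equation}\label{eq:maps}
\oM_{g,n}\xleftarrow{\ \pi_k\ }\oM_{g,n+k}\xrightarrow{\ \tau_k\ }\oM_{g+k,n+k}.
\end{equation}
The map $\pi_k$ forgets the last $k$ markings. The map $\tau_k$ glues a copy of $E$, at the point $e$, to each of these markings, and the point $e'$ of that copy becomes the new marking. We call the copies of $E$ \emph{tails}.

In genus zero all classes are tautological, so we assume that $g\ge1$, and we put
$$\chi:=2g-2+n>0.$$

\begin{thm}[{\sf Stabilization criterion}]\label{main-theorem}
For a class $\alpha\in H^*(\oM_{g,n})$ the following conditions are equivalent.
\begin{enumerate}[(i)]
\item The class $\alpha$ is tautological.
\item For every $k\ge0$ there is a class $\beta\in H^*(\oM_{g+k,n+k})$ with $\tau_k^*\beta=\pi_k^*\alpha$.
\item Such a class $\beta$ exists for one value of $k\ge 96\chi^3$.
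\end{enumerate}
\end{thm}

There is no restriction on the degree of $\alpha$, and neither $\alpha$ nor $\beta$ is assumed to be algebraic. We have not tried to optimize the bound in (iii). The criterion follows from a more precise statement.

\begin{thm}[{\sf The tautological ring as an image}]\label{image-theorem}
For $k\ge96\chi^3$ there is a class $z_k\in RH^{2k}(\oM_{g,n+k})$ with $\pi_{k*}z_k=1$, given explicitly in Definition~\ref{def-z}, such that the image of the map
\begin{equation}\label{eq:Psi}
\Psi_k: H^*(\oM_{g+k,n+k})\to H^*(\oM_{g,n}),\qquad
\Psi_k(\beta)=\pi_{k*}(z_k\cdot\tau_k^*\beta),
\end{equation}
is exactly $RH^*(\oM_{g,n})$.
\end{thm}

The dual statement is an analogue, for families of stable curves, of Thom's theorem on characteristic numbers.

\begin{crl}\label{dual-cor}
Let $k\ge96\chi^3$. A class $\gamma\in H^*(\oM_{g,n})$ has zero intersection number with every tautological class if and only if
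$$\tau_{k*}(z_k\cdot\pi_k^*\gamma)=0\quad\text{in }H^*(\oM_{g+k,n+k}).$$
\end{crl}

For example, by Petersen and Tommasi~\cite{PT} there are nonzero tautological classes which pair to zero with all tautological classes. By Corollary~\ref{dual-cor}, each of them produces a true tautological relation in higher genus.

The idea of raising the genus in order to use the stable cohomology of the mapping class group is due to Teleman~\cite{Tel}, whose work is the closest to ours. He applies it to all components of a nodal curve by means of the gluing axioms of a semisimple CohFT. A single class satisfies no such axioms, and the new ingredient which replaces them is the class $z_k$. It forces the new markings, and hence the added genus, to spread over every component of every stable curve. Its construction was suggested by the multisections used by de Jong~\cite{dJ}. The other tools are the inductive description of $H^*(\oM_{g,n})$ used in~\cite{AC,CLP} and the intersection theory of boundary strata from~\cite{GP}.

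For a field theory, Theorem~\ref{image-theorem} shows that the classes of the theory are tautological as soon as its handle element is invertible. The proof uses only the unit axiom and gluing at separating nodes. This covers the theories of~\cite{HPSV}, for which the conclusion also follows from~\cite{Tel}. We do \emph{not} prove that the classes of an arbitrary Landau-Ginzburg pair $(\bw,G)$ are tautological. For a theory which is not generically semisimple, our results turn this question into an extension problem, which we leave open.

\subsection*{Plan of the paper}
Section~\ref{sec-prelim} lists the facts about moduli of curves that we use. In Section~\ref{sec-spread} we construct $z_k$ and show that it vanishes on every stratum having a component of positive genus with few special points. In Section~\ref{sec-proof} we show that a class pulled back by $\tau_k$ is tautological up to classes pushed forward from such strata, and we deduce the results stated above. Section~\ref{sec-lg} treats field theories and Landau-Ginzburg models.

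\section{Preliminaries}\label{sec-prelim}
We work over $\C$.

\subsection{Boundary strata}
For a stable graph $\Ga$ we write $E(\Ga)$ for its set of edges, and $g(v)$ and $n(v)$ for the genus and the valence of a vertex $v$. The valence counts both legs and half-edges. Let
$$\xi_\Ga:\oM_\Ga=\prod_v\oM_{g(v),n(v)}\to\oM_{h,r}$$
be the gluing map, where $(h,r)$ is the type of $\Ga$. The ring $RH^*(\oM_{h,r})$ is spanned by the \emph{decorated strata} $\xi_{\Ga*}(y)$, where $y$ is a monomial in the $\kappa$-classes and $\psi$-classes of the factors.

We use two facts from~\cite[Appendix A]{GP}. First, tautological classes are preserved by push-forward and pull-back under forgetful and gluing maps. Here a class on $\oM_\Ga$ is called tautological if it lies in $\bigotimes_vRH^*(\oM_{g(v),n(v)})$.

The second fact describes the intersection of two strata. Let $T$ and $\Ga$ be stable graphs of the same type. A \emph{generic $(T,\Ga)$-graph} is a stable graph $A$ with contractions $A\to T$ and $A\to\Ga$ such that every edge of $A$ survives in $T$ or in $\Ga$. The fiber product of $\xi_T$ and $\xi_\Ga$ is the disjoint union of the spaces $\oM_A$ over the isomorphism classes of such graphs. The excess intersection formula gives, for any $y\in H^*(\oM_\Ga)$,
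\begin{equation}\label{eq:excess}
\xi_T^*\xi_{\Ga*}(y)=\sum_A(\xi_{A\to T})_*\Big(\xi_{A\to\Ga}^*(y)\cdot
\prod_{\epsilon\in E(T)\cap E(\Ga)}(-\psi_\epsilon-\psi'_\epsilon)\Big).
\end{equation}
Here $\xi_{A\to T}$ and $\xi_{A\to\Ga}$ are the partial gluing maps, and $\psi_\epsilon,\psi'_\epsilon$ are the $\psi$-classes at the two halves of the edge $\epsilon$.

\subsection{Cohomology of moduli of curves}\label{sec-facts}
We need the following known results.
\begin{enumerate}[(a)]
\item If $h>2d$, then for every $r$ the group $H^d(\cM_{h,r})$ is spanned by monomials in $\kappa$-classes and $\psi$-classes. This follows from Harer stability in the range $d\le(2h-2)/3$ (see~\cite{Wahl}), the Madsen-Weiss theorem~\cite{MW} and~\cite[Proposition 2.2]{Loo}.
\item The kernel of the restriction $H^d(\oM_{h,r})\to H^d(\cM_{h,r})$ is the sum of the subspaces $\xi_{\Ga*}H^{d-2}(\oM_\Ga)$ over the graphs with one edge~\cite[Corollaire 8.2.8]{Del}.
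\item Every class on $\oM_{0,r}$ is tautological~\cite{Keel}.
\item Every class in $H^2(\oM_{h,r})$ is tautological~\cite{AC}.
\end{enumerate}

The next lemma is a standard consequence of (a) and (b); compare~\cite{CLP}.

\begin{lem}\label{generators}
Every class in $H^d(\oM_{h,r})$ is a sum of classes $\xi_{\Ga*}\big(\bigotimes_v\beta_v\big)$ such that $|E(\Ga)|\le d/2$ and $\beta_v$ is tautological for each vertex with $g(v)>2d$.
\end{lem}

\begin{proof}
We use induction on $d$, for all $(h,r)$ at once. If $h\le2d$, take the graph without edges.

If $h>2d$, then by (a) and (b) the class is the sum of a tautological class and of push-forwards of classes of degree $d-2$ from graphs with one edge. Decompose these classes by the K\"unneth formula and apply the induction hypothesis to each factor. The resulting graphs have at most $1+(d-2)/2$ edges. Their non-tautological factors lie on vertices of genus at most $2(d-2)$.
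\end{proof}

\subsection{Light markings}\label{sec-light}
For $k\ge1$ let $\cN$ be Hassett's moduli stack~\cite{Has} of stable curves of genus $g$ with $n$ markings of weight $1$ and $k$ \emph{light} markings of weight $1/k$. Light markings may coincide with each other, but they avoid the nodes and the first $n$ markings. The map $\pi_k$ factors as
$$\oM_{g,n+k}\to\cN\to\oM_{g,n}.$$
Correspondingly, a stable $(n+k)$-pointed curve $C''$ determines contractions
\begin{equation}\label{eq:contractions}
C''\to C'\xrightarrow{\ \rho\ }C,
\end{equation}
which exist in families.

The total weight of the light markings is $1$. Hence every smooth rational component of $C'$ contains at least two points which are nodes or markings of weight $1$. It follows that $\rho$ contracts only chains of rational curves, and that each chain maps to a node or a marking of $C$. In particular, $\rho$ is an isomorphism over the complement of the nodes and markings of $C$.

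Finally, since $g\ge1$ and $\chi>0$, we have
\begin{equation}\label{eq:ineq}
g\le\chi,\qquad n\le\chi,\qquad 2\dim_\C\oM_{g,n}\le3\chi.
\end{equation}

\section{Spreading the markings}\label{sec-spread}
In this section we construct the class $z_k$. It is designed to vanish on the following strata.

\begin{df}
A stable graph of type $(g,n+k)$ is \emph{sparse} if it has a vertex $u$ with $g(u)\ge1$ and $n(u)\le10\chi$.
\end{df}

Here $\chi=2g-2+n$ as before, so the bound does not depend on $k$.

\subsection{The class $z_k$}
Put
$$m=3\chi,\qquad B=32\chi^2,\qquad k_0=mB=96\chi^3.$$
Let $p:\cC\to\oM_{g,n}$ be the universal curve, and let $\omega^{\log}$ be its dualizing sheaf twisted by the markings. The bundle $(\omega^{\log})^{\ot3}$ is relatively very ample~\cite{Kn}.

Choose a finite surjective morphism $S\to\oM_{g,n}$ from a projective variety~\cite[Proposition 2.6]{Vis}. Let $P$ be the pull-back of a sufficiently ample line bundle on the coarse space of $\oM_{g,n}$. Then
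$$\cL:=(\omega^{\log})^{\ot3}\ot p^*P$$
becomes globally generated on $\cC_S=\cC\times_{\oM_{g,n}}S$. It has degree $m$ on each fiber and positive degree on each component of each fiber.

Let $p':\cC'\to\cN$ be the universal curve over the Hassett space with $k_0$ light markings. Divide these markings into $B$ blocks of size $m$, and let $D_b\subset\cC'$ be the sum of the markings in the block $b$. This is an effective relative Cartier divisor of degree $m$. So we have vector bundles on $\cN$
\begin{equation}\label{eq:V}
V_b:=p'_*\big(\rho^*\cL|_{D_b}\big),\qquad V:=\bigoplus_{b=1}^BV_b,
\end{equation}
of ranks $m$ and $k_0$. We use the same letters for their pull-backs to $\oM_{g,n+k_0}$.

\begin{df}\label{def-z}
Set
$$z_{k_0}:=\frac{c_{k_0}(V)}{(m!)^B},\qquad
z_{k+1}:=\frac{\psi_{n+k+1}\cdot f^*z_k}{\chi+k}\quad\text{for }k\ge k_0,$$
where $f:\oM_{g,n+k+1}\to\oM_{g,n+k}$ forgets the last marking.
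\end{df}

\begin{prop}\label{spread}
For every $k\ge k_0$ we have:
\begin{enumerate}[(i)]
\item the class $z_k$ is tautological;
\item $\pi_{k*}z_k=1$;
\item $\xi_\De^*z_k=0$ for every sparse graph $\De$.
\end{enumerate}
\end{prop}

\subsection{Zeros of sections of $V$}
Consider curves as in~\eqref{eq:contractions}. A section $s$ of $\cL|_C$ defines a vector $\rho^*s|_{D_b}$ in the fiber of $V_b$.

\begin{lem}\label{zeros}
Suppose that $s$ has finitely many zeros, none of which is a node or a marking of $C$. Then $\rho^*s|_{D_b}=0$ if and only if $D_b$ is the divisor of $\rho^*s$. In this case every component of $C$ contains a zero of $s$ which is the image of a marking from the block $b$.
\end{lem}

\begin{proof}
By Section~\ref{sec-light}, the map $\rho$ is an isomorphism over a neighborhood of the zeros of $s$. So the zero scheme of $\rho^*s$ is a divisor of degree $m$ in the smooth locus of $C'$. It contains the divisor $D_b$, which also has degree $m$, exactly when the two are equal. The last claim holds because $\cL$ has positive degree on every component.
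\end{proof}

\begin{proof}[Proof of Proposition~\ref{spread}]
We first take $k=k_0$.

\medskip\noindent{\sf Part} (i).
Adding the markings of $D_b$ one at a time gives a filtration of $V_b$ whose quotients are line bundles. So $c_{k_0}(V)$ is a product of divisor classes, and it is tautological by Section~\ref{sec-facts}(d).

\medskip\noindent{\sf Part} (ii).
The class $\pi_{k*}z_k$ has degree zero, so we can compute it on the fiber over a smooth curve $C$. Choose sections $s_1,\ldots,s_B$ of the very ample bundle $\cL|_C$ whose divisors are reduced, pairwise disjoint, and disjoint from the $n$ markings. They define a section of $V$ on this fiber.

By Lemma~\ref{zeros}, the zeros of this section are the $(m!)^B$ configurations in which the block $b$ lists the zeros of $s_b$ in some order. Near such a configuration the fiber is an open subset of $C^{k}$. The components of our section there are the values $s_b(x_i)$, where $x_i$ runs over the markings of the block $b$. Hence every zero is simple, and $\pi_{k*}c_{k_0}(V)=(m!)^B$.

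\medskip\noindent{\sf Part} (iii).
We have $\dim\cC_S=\chi+g\le2\chi$. Since $\cL$ is globally generated on $\cC_S$, general sections
$$s_1,\ldots,s_B\in H^0(\cC_S,\cL)$$
have the following property:
\begin{equation}\label{eq:general}
\text{at most $2\chi$ of the sections $s_b$ vanish at any one point of $\cC_S$.}
\end{equation}
They define a section $\sigma$ of the pull-back of $V$ to
$$X:=\oM_\De\times_{\oM_{g,n}}S.$$
The map $X\to\oM_\De$ is finite and surjective, and $\oM_\De$ is smooth and proper. So pull-back to $X$ is injective on rational cohomology, and it suffices to prove that $\sigma$ has no zeros.

Suppose that $\sigma$ vanishes at a point of $X$, and let $C''\to C'\to C$ be the corresponding curves. Call a component of $C''$ \emph{essential} if it is not contracted in $C$. We count the special points of a component, that is, its markings and branches of nodes, on its normalization. We will obtain two incompatible bounds.

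\medskip
\emph{Every essential component has at least $13\chi$ special points.}
Let $\Sigma\subset C$ consist of the nodes, the $n$ markings, and one further arbitrary point. Then $\Sigma$ meets every component of $C$, and by~\eqref{eq:ineq}
$$|\Sigma|\le(3g-3+n)+n+1=\chi+g+n\le3\chi.$$
By~\eqref{eq:general}, at most $6\chi^2$ of the sections $s_b$ vanish somewhere on $\Sigma$. Each of the remaining sections satisfies the hypothesis of Lemma~\ref{zeros}, and there are at least $26\chi^2$ of them.

Let $Z$ be a component of $C$. By the lemma, each of these sections vanishes at a point of $Z\setminus\Sigma$ which is the image of a light marking. By~\eqref{eq:general} again, we obtain at least
$$\frac{26\chi^2}{2\chi}=13\chi$$
distinct points of $Z\setminus\Sigma$ in this way. On the component of $C''$ which maps onto $Z$, each of these points is either a marking or a node at which a rational tree is attached. This proves the first bound.

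\medskip
\emph{Some essential component has at most $12\chi$ special points.}
Let $u$ be a vertex of $\De$ with $g(u)\ge1$ and $n(u)\le10\chi$. Let $C_u$ be the corresponding stable curve of type $(g(u),n(u))$, which may be reducible. The fibers of $C''\to C$ are points or trees of smooth rational curves. Since $C_u$ is connected and has positive arithmetic genus, it is not contracted to a point. So it has an essential component $Z''$.

Let $Z''$ have geometric genus $h$ and $r$ special points. The quantity $2h-2+r$ is positive for each component of $C_u$, and its sum over all components is $2g(u)-2+n(u)$. Therefore
$$r\le2g(u)+n(u)\le2\chi+10\chi.$$
This proves the second bound. The contradiction shows that $\sigma$ has no zeros, which gives (iii) for $k=k_0$.

\medskip
It remains to pass from $k$ to $k+1$. Part (i) is clear, and part (ii) follows from $f_*\psi_{n+k+1}=\chi+k$.

For part (iii), let $\De$ be a sparse graph of type $(g,n+k+1)$. Let $\De'$ be obtained from it by removing the last leg and stabilizing. This operation keeps every vertex of positive genus and does not increase its valence, so $\De'$ is sparse. The map $f\circ\xi_\De$ factors through $\xi_{\De'}$, hence $\xi_\De^*f^*z_k=0$.
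\end{proof}

\section{Restriction to curves with elliptic tails}\label{sec-proof}
In this section we study the map $\tau_k^*$ and prove Theorems~\ref{main-theorem} and~\ref{image-theorem}.

\subsection{The restriction formula}
Let $T$ be the stable graph of type $(g+k,n+k)$ defined as follows. It has a central vertex of genus $g$ carrying the legs $1,\ldots,n$. For $i=1,\ldots,k$ it has a vertex $t_i$ of genus one, which carries the leg $n+i$ and is joined to the central vertex by an edge $\epsilon_i$. Then $\tau_k$ is the restriction of $\xi_T$ to
$$\oM_{g,n+k}\times\{(E,e,e')\}^k\to\oM_{g,n+k}\times(\oM_{1,2})^k=\oM_T.$$

Classes of positive degree on the factors $\oM_{1,2}$ restrict to zero. So a term of~\eqref{eq:excess} can contribute to $\tau_k^*\xi_{\Ga*}(y)$ only if no edge of $A$ is contracted to a vertex $t_i$. We call such a graph $A$ \emph{admissible}.

An admissible graph is obtained by attaching $t_1,\ldots,t_k$ to the last $k$ legs of a stable graph $\De(A)$ of type $(g,n+k)$. All edges of $\De(A)$ survive in $\Ga$. Put
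$$I(A):=\{i\mid\epsilon_i\text{ survives in }\Ga\}.$$
Then $|E(\Ga)|=|E(\De(A))|+|I(A)|$, and~\eqref{eq:excess} gives
\begin{equation}\label{eq:restriction}
\tau_k^*\xi_{\Ga*}(y)=\sum_{A\text{ admissible}}\xi_{\De(A)*}\Big(y_A\cdot\prod_{i\in I(A)}(-\psi_{n+i})\Big).
\end{equation}
Here $y_A\in H^*(\oM_{\De(A)})$ is obtained from $\xi_{A\to\Ga}^*(y)$ by fixing the tails.

\subsection{Arbitrary classes}
\begin{prop}\label{sparse-support}
Let $\beta\in H^d(\oM_{g+k,n+k})$ with $d\le3\chi$. Then $\tau_k^*\beta$ is the sum of a tautological class and of classes $\xi_{\De*}(x)$, where $\De$ is sparse and $x\in H^*(\oM_\De)$.
\end{prop}

\begin{proof}
By linearity, we may assume that $\beta=\xi_{\Ga*}(y)$ with $y=\bigotimes_v\beta_v$ as in Lemma~\ref{generators}. Fix an admissible graph $A$ and put $\De=\De(A)$. Call a vertex $u$ of $\De$ \emph{small} if its image $v$ under $A\to\Ga$ satisfies $g(v)\le2d$.

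We bound the valence of a small vertex $u$. Its legs and half-edges are of three kinds.
\begin{itemize}
\item Legs numbered $1,\ldots,n$. There are at most $n$ of them.
\item Halves of edges of $\De$, and legs $n+i$ with $i\in I(A)$. Together there are at most $2|E(\Ga)|\le d$ of them.
\item Legs $n+i$ with $i\notin I(A)$. For such a leg the edge $\epsilon_i$ is contracted in $\Ga$, so $t_i$ maps to $v$ and contributes $1$ to its genus. There are at most $g(v)\le2d$ of them.
\end{itemize}
Hence $n(u)\le n+3d\le10\chi$ by~\eqref{eq:ineq}. If some small vertex has positive genus, then $\De$ is sparse, and the term of $A$ in~\eqref{eq:restriction} has the required form.

Suppose now that all small vertices have genus zero. The class $y_A$ is the product of the pull-backs of the classes $\beta_v$. If $g(v)>2d$, then $\beta_v$ is tautological, and so is its pull-back. If $g(v)\le2d$, then, once the tails are fixed, the pull-back of $\beta_v$ involves only the moduli spaces of small vertices. These have genus zero, so the pull-back is tautological by Section~\ref{sec-facts}(c) and the K\"unneth formula. Thus $y_A$ is tautological, and so is the term of $A$.
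\end{proof}

\subsection{Tautological classes}
\begin{prop}\label{surjective}
For every $k\ge0$ the map
$$\tau_k^*:RH^*(\oM_{g+k,n+k})\to RH^*(\oM_{g,n+k})$$
is surjective.
\end{prop}

\begin{proof}
Consider a decorated stratum
\begin{equation}\label{eq:target}
\xi_{\De*}\Big(x\cdot\prod_{i=1}^k\psi_{n+i}^{a_i}\Big),
\end{equation}
where the monomial $x$ does not involve $\psi_{n+1},\ldots,\psi_{n+k}$. Let $I=\{i\mid a_i>0\}$. We construct a stable graph $\Ga$ of type $(g+k,n+k)$ from $\De$.
\begin{itemize}
\item For each $i\notin I$, increase by one the genus of the vertex carrying the leg $n+i$.
\item For each $i\in I$, turn the leg $n+i$ into an edge leading to a new vertex of genus one, and place the leg $n+i$ on this new vertex.
\end{itemize}
Decorate $\Ga$ by the monomial $y$ which consists of $x$ and, for each $i\in I$, of the factor $\psi^{a_i-1}$ at the half-edge which used to be the leg $n+i$. We claim that $\tau_k^*\xi_{\Ga*}(y)$ is $(-1)^{|I|}$ times the class~\eqref{eq:target}.

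Let $v_i$ be the vertex of $\Ga$ carrying the leg $n+i$. It has type $(1,2)$ exactly when $i\in I$. Indeed, for $i\notin I$ a vertex of this type would come from a vertex of $\De$ of type $(0,2)$, which is unstable.

Let $A$ be an admissible graph. Its vertex $t_i$ maps to $v_i$. If $\epsilon_i$ survives in $\Ga$, then $t_i$ is the whole preimage of $v_i$, so $v_i$ has type $(1,2)$. Conversely, suppose that $v_i$ has type $(1,2)$ and that $\epsilon_i$ is contracted. Removing $t_i$ from the preimage of $v_i$ would leave a stable graph of type $(0,2)$, which is impossible. We conclude that $I(A)=I$.

Every edge of $A$ survives in $T$ or in $\Ga$. So $A$ is obtained from $\Ga$ by splitting $t_i$ off $v_i$ for each $i\notin I$. This determines $A$ and both of its contractions, and it gives $\De(A)=\De$. Hence the sum~\eqref{eq:restriction} has a single term.

The class $\kappa_j$ of a vertex of $\Ga$ pulls back to the sum of the classes $\kappa_j$ of the vertices over it. For $j>0$ these classes vanish on the fixed tails. Therefore
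$$y_A=x\cdot\prod_{i\in I}\psi_{n+i}^{a_i-1},$$
and the claim follows from~\eqref{eq:restriction}.
\end{proof}

\subsection{Proofs of the main results}
\begin{proof}[Proof of Theorem~\ref{image-theorem}]
By Proposition~\ref{spread}, the class $z_k$ is tautological and $\pi_{k*}z_k=1$. The projection formula then shows that
\begin{equation}\label{eq:inverse}
\tau_k^*\beta=\pi_k^*\alpha\quad\text{implies}\quad\Psi_k(\beta)=\alpha.
\end{equation}

We first show that $\Psi_k(\beta)$ is tautological for every $\beta\in H^d(\oM_{g+k,n+k})$. The map $\Psi_k$ preserves degrees, so by~\eqref{eq:ineq} we may assume that $d\le3\chi$. Proposition~\ref{sparse-support} gives
$$\tau_k^*\beta=\theta+\sum_\De\xi_{\De*}(x_\De),$$
where $\theta$ is tautological and the graphs $\De$ are sparse. By Proposition~\ref{spread}(iii),
$$z_k\cdot\xi_{\De*}(x_\De)=\xi_{\De*}(\xi_\De^*z_k\cdot x_\De)=0.$$
Hence $\Psi_k(\beta)=\pi_{k*}(z_k\cdot\theta)$ is tautological.

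Conversely, let $\alpha$ be tautological. Then $\pi_k^*\alpha$ is tautological, and Proposition~\ref{surjective} provides a class $\beta$ with $\tau_k^*\beta=\pi_k^*\alpha$. By~\eqref{eq:inverse}, the class $\alpha$ lies in the image of $\Psi_k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main-theorem}]
Condition (i) implies (ii) by Proposition~\ref{surjective}, and (ii) clearly implies (iii). If (iii) holds, then $\alpha=\Psi_k(\beta)$ by~\eqref{eq:inverse}, and this class is tautological by Theorem~\ref{image-theorem}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{dual-cor}]
For every $\beta\in H^*(\oM_{g+k,n+k})$ the projection formula gives
$$\int_{\oM_{g+k,n+k}}\tau_{k*}(z_k\cdot\pi_k^*\gamma)\cdot\beta
=\int_{\oM_{g,n}}\gamma\cdot\Psi_k(\beta).$$
The statement follows from Theorem~\ref{image-theorem} and Poincar\'e duality on $\oM_{g+k,n+k}$.
\end{proof}

\section{Field theories and Landau-Ginzburg models}\label{sec-lg}

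\subsection{The handle element}
Let $K$ be a field of characteristic zero. Let $\cH$ be a finite-dimensional $\mathbb{Z}/2$-graded $K$-vector space with an even nondegenerate supersymmetric pairing and an even element $\one$. Consider even $S_r$-equivariant maps
$$\Lambda_{h,r}:\cH^{\ot r}\to H^*(\oM_{h,r})\ot K$$
which satisfy the following two CohFT axioms:
\begin{itemize}
\item inserting $\one$ corresponds to pull-back under the forgetful map;
\item the restriction to a separating boundary divisor is the contraction of the classes of the two components by the inverse of the pairing.
\end{itemize}
We impose no condition at nonseparating nodes.

Define the \emph{handle operator} $\mathsf H:\cH\to\cH$ by requiring that $\langle\mathsf Hb,c\rangle$ be the degree zero part of $\Lambda_{1,2}(b,c)$. For a CohFT this operator is multiplication by the \emph{handle element} $\mathsf H\one$, the image of the inverse pairing under the product $\cH\ot\cH\to\cH$. If the Frobenius algebra has a basis of orthogonal idempotents $e_i$, then
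\begin{equation}\label{eq:handle}
\mathsf H\one=\sum_i\frac{e_i}{\langle e_i,e_i\rangle},
\end{equation}
which is invertible.

\begin{prop}\label{field-theory}
Let $a\in\cH^{\ot n}$ and $k\ge96\chi^3$.
\begin{enumerate}[(i)]
\item For all even $b_1,\ldots,b_k\in\cH$, the class
$$\pi_{k*}\big(z_k\cdot\Lambda_{g,n+k}(a,\mathsf Hb_1,\ldots,\mathsf Hb_k)\big)$$
is tautological.
\item If $\one$ lies in the image of $\mathsf H$, then $\Lambda_{g,n}(a)$ is tautological.
\end{enumerate}
\end{prop}

\begin{proof}
Applying the gluing axiom at the $k$ nodes of the tails, we obtain
$$\tau_k^*\Lambda_{g+k,n+k}(a,b_1,\ldots,b_k)=\Lambda_{g,n+k}(a,\mathsf Hb_1,\ldots,\mathsf Hb_k).$$
So (i) follows from Theorem~\ref{image-theorem}. If $\mathsf Hb=\one$, take every $b_i$ equal to $b$. The right-hand side becomes $\pi_k^*\Lambda_{g,n}(a)$, and (ii) follows from Theorem~\ref{main-theorem}.
\end{proof}

\subsection{Invertible polynomials}
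As an illustration we recover the following consequence of~\cite{HPSV} and~\cite{Tel}, without using the classification of semisimple theories.

\begin{crl}
Let $\bw$ be an invertible polynomial. Then all classes of the matrix factorization CohFT~\cite{PV} of $(\bw,G_\bw)$ are tautological, including those with broad insertions.
\end{crl}

\begin{proof}
Let $\bt$ be a formal point of the state space, and let $K$ be an algebraic closure of the fraction field of $\C[[\bt]]$. The shifted classes
$$\Lambda^\bt_{g,n}(a)=\sum_{j\ge0}\frac1{j!}\,\pi_{j*}\Lambda_{g,n+j}(a,\bt,\ldots,\bt)$$
form a CohFT with unit over $K$ (see~\cite[Section 1]{PPZ}).

By~\cite[Theorem 1.3]{HPSV}, its Frobenius algebra is the algebra at the generic point of Saito's Frobenius manifold of the dual polynomial $\bw^T$. This algebra is semisimple, since a general member of the miniversal unfolding is a Morse function. By~\eqref{eq:handle} and Proposition~\ref{field-theory}(ii), the class $\Lambda^\bt_{g,n}(a)$ lies in $RH^*(\oM_{g,n})\ot K$. Hence each of its Taylor coefficients in $\bt$ is tautological, and the constant term is $\Lambda_{g,n}(a)$.
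\end{proof}

\begin{rem}
Part (i) of Proposition~\ref{field-theory} applies to every admissible pair $(\bw,G)$ and to the Gromov-Witten theory of every smooth projective variety. Part (ii) does not, since the handle element may be nilpotent after every shift. For such a theory, Theorem~\ref{main-theorem} says that its classes are tautological exactly when they extend along elliptic tails, but the gluing axiom does not supply the extensions.
\end{rem}

\end{document}
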